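# Faster High Accuracy Sparse Linear Programming from Cancellation-Free Decompositions

Claude

*Autonomous unpublished manuscript*

## Abstract

A tall linear program with an $m\times n$ constraint matrix can be solved to high accuracy in nearly linear time if the matrix is dense [BLL+21], or if it has two nonzeros per row [JKLS25]. Three nonzeros per row suffice to express every linear program. For this case, the best bound on tall instances has remained the $\tilde O(m\sqrt n+n^{2.5})$ of Lee and Sidford.

We give a randomized algorithm that runs in $m^{1+o(1)}+n^{2.5+o(1)}$ time on matrices with three or four arbitrary real entries per row. For any constant number $s\ge3$ of nonzeros per row, the time is $m^{1+o(1)}+n^{\lceil s/2\rceil+1/2+o(1)}$. Consequently, optimal transport with $s$ marginals on $n$ points can be solved to high accuracy in $n^{s+o(1)}$ time. This is almost linear in the size of the cost tensor and improves on $\tilde O(n^{s+1/2})$.

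Our starting point is an idea that van den Brand and Zhang used for multi-commodity flow: the large entries of a matrix-vector product can be found by splitting each row into simple terms that do not cancel. Their splitting is an explicit formula for one family of matrices. We show that such a splitting can be maintained for every matrix whose rows each touch two small blocks of columns.

## 1 Introduction

We consider linear programs (LPs) of the form

$$\min\ c^\top x\quad\text{subject to}\quad \mathbf A^\top x=b,\quad \underline x\le x\le\overline x,\tag{1}$$

where $\mathbf A\in\mathbb R^{m\times n}$ and $m\ge n$. The LP is *$s$-sparse* if every row of $\mathbf A$ has at most $s$ nonzero entries. Flows and generalized flows are 2-sparse. Fractional matching in $s$-uniform hypergraphs and optimal transport with $s$ marginals are $s$-sparse. We are interested in high accuracy, meaning that an inverse polynomial error does not cost a polynomial factor in time.

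For constant $s$, the method of Lee and Sidford [LS14, LS15] takes $\tilde O(\sqrt n)$ iterations and $\tilde O(m\sqrt n+n^{2.5})$ time. Later work avoids reading the whole matrix in each iteration and achieves $\tilde O(mn+n^{2.5})$ time [BLSS20, BLL+21]. That is nearly linear for tall dense matrices, but it is no improvement for sparse ones. For $s=2$, graph techniques give $\tilde O(m+n^{1.5})$ time, first for incidence matrices [BLN+20, BLL+21] and recently for arbitrary entries [JKLS25].

This progress stops at $s=3$, where LPs lose their graph structure. The 2-commodity flow LP is 3-sparse, and it is as hard as a general LP [Ita78, DKZ22]. These reductions produce instances with $m=O(n)$, so they leave the following question open.

> *Can tall linear programs with three or more nonzeros per row be solved in almost-linear time?*

We answer it affirmatively for every constant $s$, once $m\ge n^{\lceil s/2\rceil+1/2}$. For $s=3$ and $s=4$, the threshold is $m\ge n^{2.5}$.

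### 1.1 High Accuracy Results

Let $W$ bound the absolute values of all entries of $\mathbf A,b,c,\underline x,\overline x$ and $1/(\overline x-\underline x)$. A number is *quasi-polynomially bounded* if it is at most $2^{\operatorname{polylog}m}$. The notation $\widehat O$ hides factors of $2^{O(\log^{5/6}m)}=m^{o(1)}$.

**Theorem 1.1.** *Let $s\ge3$ be a constant. Suppose we are given a feasible $s$-sparse LP (1) and $\delta\in(0,1)$, with $W/\delta$ quasi-polynomially bounded. With high probability, in time*

$$\widehat O\big(m+n^{\lceil s/2\rceil+1/2}\big)$$

*we can compute $x$ with $\underline x\le x\le\overline x$, $\|\mathbf A^\top x-b\|_\infty\le\delta$ and $c^\top x\le \mathrm{OPT}+\delta$.*

*More generally, suppose we are given $N$ sets of at most $\operatorname{polylog}m$ columns each and, for every row, two of these sets that cover its support. Then the time is $\widehat O(m+N\sqrt n+n^{2.5})$.*

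This improves on [LS15] by a polynomial factor whenever $m\ge n^{\lceil s/2\rceil+\Omega(1)}$. Solvers based on fast matrix multiplication [CLS19] take at least $m^2$ time, whatever the matrix multiplication exponent is. Our algorithm does not use fast matrix multiplication.

In multimarginal optimal transport, we are given probability vectors $r_1,\dots,r_s\in\mathbb R^n$ and a cost tensor $C$ indexed by $[n]^s$. The task is to find a cheapest nonnegative tensor with these marginals. For $s\ge3$ this is not a flow problem [LHCJ22]. For costs in $[-1,1]$ and additive error $\epsilon$, the best known bounds are $\tilde O(n^s/\epsilon)$ and $\tilde O(n^{s+1/2})$; see [ASA+26].

**Theorem 1.2.** *Let $s\ge3$ be a constant, and let $\|C\|_\infty/\epsilon$ be quasi-polynomially bounded. With high probability, in $n^{s+o(1)}$ time we can compute a nonnegative tensor with marginals exactly $r_1,\dots,r_s$ and cost at most $\mathrm{OPT}+\epsilon$.*

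We do not obtain $\operatorname{nnz}(\mathbf A)^{1+o(1)}+\operatorname{poly}(n)$ time with a polynomial that is independent of $s$. That question remains open.

### 1.2 Techniques

The interior point method (IPM) of [BLL+21] reduces solving an LP to data structure problems. For sparse matrices, the bottleneck is the *heavy hitter* problem: given $h$, find the large entries of $\mathbf Ah$ without computing the whole product.

**Cancellation.** Van den Brand and Zhang [BZ23] solve this problem for the matrices that arise in multi-commodity flow. They write each entry of the product as a sum of simple terms and search for large terms instead of large sums. This is fast only if the terms do not cancel. Their key lemma gives a splitting in which the squares of the terms add up to at most four times the squared norm of the product.

Their splitting relies on the special weights of multi-commodity flow. We construct one, with a subpolynomial loss, for arbitrary weights.

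**Definition 1.3.** A *two-block matrix* $\mathbf B$ of block size $k$ is given by a bipartite multigraph $(V,E)$ and vectors $a_{e,u},a_{e,v}\in\mathbb R^k$ for each edge $e=uv$. It maps $h=(h_u)_{u\in V}$, where $h_u\in\mathbb R^k$, to

$$(\mathbf Bh)_e=\langle a_{e,u},h_u\rangle+\langle a_{e,v},h_v\rangle .$$

**Theorem 1.4.** *Let $k\le\operatorname{polylog}m$, and let $\Gamma\ge1$ be quasi-polynomially bounded. There is a data structure for a two-block matrix $\mathbf B$ with $N$ vertices, at most $m$ edges at any time, and $\|a_{e,u}\|_2\le\Gamma$ throughout. It starts with no edges and supports $\operatorname{poly}(m)$ of the following operations.*

- *Insert or Delete an edge, in $\widehat O(1)$ amortized time.*
- *Query$(h)$, in $\widehat O(N)$ amortized time. This prepares a vector $\mu\in\mathbb R^E$ with*

$$\mu_e\ge(\mathbf Bh)_e^2\ \text{ for all }e,\qquad \|\mu\|_1\le\widehat O\big(\|\mathbf Bh\|_2^2+\|h\|_2^2/\Gamma\big).$$

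*Until the next operation, we can read an entry of $\mu$, or draw an edge $e$ with probability $\mu_e/\|\mu\|_1$, in $\tilde O(1)$ time. We can also list all $e$ with $\mu_e\ge\theta$ in $\widehat O(N+\|\mu\|_1/\theta)$ time. The guarantees hold with high probability against an adaptive adversary.*

**Learning the splitting.** We decompose the graph into pieces on which cancellation is confined to $m^{o(1)}$ directions. These directions change as edges are deleted, and we never compute them. When a query suffers from cancellation, we store the query itself, and a pigeonhole argument shows that this happens only $m^{o(1)}$ times per piece.

### 1.3 Related work

**Heavy hitters.** The data structure of [BLN+20] decomposes a graph into expanders, subtracts the mean of $h$ on each, and inspects the edges at vertices with large values. The closest result to Theorem 1.4 is that of Jiang, Kapralov, Li and Sidford [JKLS25], which handles $k=1$ with only polylogarithmic overhead. They replace the constant vector by one approximate eigenvector per expander, and they check at query time whether it is still adequate. Our stored queries extend that idea. Their data structure is also used in [JLSZ26] for convex sums of functions of two variables. Liu, Peng, Tang, Weng and Yang [LPT+25] treat tall dense problems with block constraints.

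**Decompositions.** Chen, Khanna and Li [CKL22] develop a static expander decomposition for graphs with rank-one matrix weights, in order to prove sketching lower bounds. The connection between random walks, small non-expanding sets and the number of large eigenvalues goes back to Arora, Barak and Steurer [ABS15]. We also use truncated random walks [ST04], a determinant potential as in online row sampling [CMP16], and the logarithmic method [BS80].

### 1.4 Organization

Section 2 gives an overview. Section 3 constructs the graph decomposition, and Section 4 uses it to prove Theorem 1.4. Section 5 combines the data structure with the IPM to prove Theorems 1.1 and 1.2.

### 1.5 Preliminaries

We count exact operations on real numbers. Logarithms are in base 2, and $L=\log m$. We assume that $m$ is sufficiently large. The notation $\tilde O$ hides $\operatorname{polylog}m$ factors. "With high probability" means with probability $1-m^{-C}$ for any desired constant $C$.

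We write $\|h\|$ for the Euclidean norm and $\|h\|_{\mathbf M}^2=h^\top\mathbf Mh$. For a vertex set $U$, the vector $h_U$ is $h$ with all blocks outside $U$ set to zero. For positive definite matrices, $\mathbf M\approx_\epsilon\mathbf M'$ means $e^{-\epsilon}\mathbf M'\preceq\mathbf M\preceq e^{\epsilon}\mathbf M'$. For vectors $g,v$, the matrices $\mathbf G,\mathbf V$ in Section 5 are the corresponding diagonal matrices.

Throughout, we fix

$$t=\lceil L^{1/3}\rceil,\qquad\lambda=2^{-L^{2/3}},\qquad R=2^{L^{5/6}},\qquad\eta=2\lambda t(L+1).$$

Note that $\lambda^t\le1/m$.

## 2 Technical Overview

### 2.1 Sparse LPs as Two-Block Matrices

One could treat all rows with the same support as a small dense matrix. A query would then visit up to $n^s$ supports, which saves nothing when the supports are distinct.

Instead, we cut each support into two halves and create a vertex for every half that occurs. The block $h_u$ holds the coordinates of $h$ in the half $u$. This turns an $s$-sparse matrix into a two-block matrix with $k=\lceil s/2\rceil$ and $N=O(n^{\lceil s/2\rceil})$. The IPM has $\tilde O(\sqrt n)$ iterations, so a query overhead of $\widehat O(N)$ gives the bound in Theorem 1.1.

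If all nonzero entries are 1, as in optimal transport, only the sum of each block matters. The two-block matrix is then an incidence matrix up to signs, and the graph data structures of [BLN+20, BLL+21] could be used in place of ours. The difficulty lies in general coefficients.

### 2.2 Cancellation-Free Decompositions

The obvious splitting of $(\mathbf Bh)_e$ is into its two summands. Large summands are easy to find vertex by vertex, but they may be far larger than their sum.

Suppose we have stored vectors $z_1,z_2,\dots$, together with the products $\mathbf Bz_j$. For any coefficients $y$ and $h'=h-\sum_jy_jz_j$, we have

$$(\mathbf Bh)_e=\langle a_{e,u},h'_u\rangle+\langle a_{e,v},h'_v\rangle+\sum_jy_j(\mathbf Bz_j)_e.\tag{2}$$

All terms in (2) are easy to search. We want a few vectors $z_j$ such that, for a suitable $y$, the squares of the terms add up to $\widehat O(\|\mathbf Bh\|^2)$.

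Ordinary expansion does not guarantee that few vectors suffice. Take $k=2$. Let the edges of an expander compare the first coordinates of their endpoints, and let the edges of many disjoint bicliques of the same degree compare the second coordinates. The union is an expander, yet $\mathbf B$ has a kernel vector for every biclique.

### 2.3 Flat Graphs

We therefore ask for more than expansion. In a *flat* graph, a walk of $t$ steps either dies or spreads almost evenly, except with probability $\eta$. The normalized matrix $\mathbf B^\top\mathbf B$ is the identity plus a matrix that is dominated, block by block, by a polylogarithmic multiple of the walk matrix. Over $t$ steps this comparison loses a factor $2^{O(L^{1/3}\log L)}$, which is much smaller than $1/\eta$.

It follows that cancellation is confined to a subspace of dimension $m^{o(1)}$, and that the vectors in this subspace are spread over many vertices. The first fact limits the number of vectors we must store. The second shows that changes at a few vertices cannot make the stored vectors useless.

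**Summary.** We partition the edges into flat pieces, learn the vectors $z_j$ on each piece from the queries, and search the terms of (2). This supplies the heavy hitter and sampling routines of the IPM. Its linear systems can be solved by sampling and conjugate gradients, because the rows are sparse.

## 3 Flat Decomposition

This section concerns only graphs. Adjacency matrices count parallel edges with multiplicity.

**Definition 3.1.** Let $H$ be a multigraph with $n_H$ vertices and maximum degree at most $d$. Let $\mathbf P$ be its adjacency matrix divided by $d$. The pair $(H,d)$ is *flat* if every vertex $u$ satisfies

$$\sum_w\max\Big\{0,\ \mathbf P^t(u,w)-\frac{(t+1)R}{n_H}\Big\}\le\eta .$$

The matrix $\mathbf P$ is symmetric, and its row sums are at most 1. Deleting edges can only decrease the entries of $\mathbf P^t$. Hence *a flat pair stays flat under arbitrary edge deletions*, with $n_H$ and $d$ unchanged.

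**Theorem 3.2.** *Given a bipartite multigraph with $N$ vertices and $m'\le m$ edges, with high probability we can partition its edges into flat pairs $(H,d_H)$ in $\widehat O(m')$ time. The vertices of each $H$ are copies of original vertices, each edge joins copies of its original endpoints, and*

$$\sum_Hn_H\le\widehat O(N),\qquad\sum_Hn_Hd_H\le Lm'.$$

We prove this by repeatedly removing small subgraphs with the following lemma.

**Lemma 3.3.** *Let $G$ be a multigraph with $n'\le2m$ vertices, at most $m$ edges, and maximum degree at most $d$. With high probability, in $\widehat O(n'd)$ time we can find vertex sets $S_1,\dots,S_q$ with*

$$|S_i|\le \frac{n'}{3\sqrt R},\qquad\sum_i|S_i|\le2^{O(L^{2/3})}n'.$$

*Moreover, if $H$ is obtained from $G$ by deleting every edge that lies inside some $S_i$, then $(H,d)$ is flat.*

*Proof of Theorem 3.2.* Consider a graph with $m_0\ge1$ edges and $n_0$ non-isolated vertices, and let $d=\lceil m_0/n_0\rceil$. Split each vertex $u$ into $\lceil\deg(u)/d\rceil$ copies of degree between 1 and $d$. The resulting number $n'$ of vertices satisfies

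$$n'\le n_0+2m_0/d\le3n_0,\qquad n'\le2m_0,\qquad n'd\le n_0d+2m_0\le5m_0 .$$

Apply Lemma 3.3 and output $(H,d)$. Assign each deleted edge to the first set $S_i$ that contains it, and recurse on the resulting subgraphs.

Each subgraph has at most $n_0/\sqrt R$ vertices, so the recursion has depth $O(L^{1/6})$. From one depth to the next, the total number of vertices grows by a factor $2^{O(L^{2/3})}$. This gives $\sum_Hn_H\le2^{O(L^{5/6})}N$.

The graphs at any one depth are edge-disjoint, so their values $n'd$ add up to at most $5m'$. This gives the second bound and the running time. ∎

### 3.1 Removing Small Subgraphs

*Proof of Lemma 3.3.* Let $\mathbf P$ be the adjacency matrix of $G$ divided by $d$, and let $\theta_0=R/n'\ge1/m$. A *scale* is a number $\theta=2^i\theta_0<1$ with $i\ge0$. There are at most $L+1$ scales. Define

$$X(u,\theta)=\{w:\ \mathbf P^j(u,w)>\lambda\theta\text{ for some }0\le j\le t\}.$$

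**Construction.** For each scale $\theta$, make each vertex a *seed* independently with probability $p_\theta=\min\{1,CL\theta/\lambda\}$, where $C$ is a large constant.

For a seed $w$, let $\zeta=\lambda\theta/t$, and let $x_0$ be the indicator vector of $w$. Obtain $x_{j+1}$ from $\mathbf Px_j$ by setting all entries below $\zeta$ to zero. By induction, $0\le\mathbf P^jx_0-x_j\le j\zeta$ entrywise. The set of this seed is the union of the supports of $x_0,\dots,x_t$. It contains every $u$ with $w\in X(u,\theta)$.

Since $\|x_j\|_1\le1$, the set has at most $t(t+1)/(\lambda\theta)$ vertices. As $\theta\ge R/n'$, this is at most $n'/(3\sqrt R)$. By a Chernoff bound, there are at most $2p_\theta n'$ seeds at scale $\theta$. The sets therefore have total size $O(L^2t^2\lambda^{-2})\,n'$. They can be computed in $\tilde O(d)$ time per element.

**The remaining edges.** Fix an edge $uv$ and a scale $\theta$. If $X(u,\theta)\cap X(v,\theta)$ has more than $\lambda/\theta$ elements, then it contains a seed of scale $\theta$ except with probability $e^{-CL}$. In that case the edge is deleted. By a union bound, with high probability,

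$$|X(u,\theta)\cap X(v,\theta)|\le\lambda/\theta\quad\text{for all edges }uv\text{ of }H\text{ and all scales }\theta.\tag{3}$$

**Flatness.** Fix $u$, and give every walk $u=w_t,w_{t-1},\dots,w_0$ in $H$ the weight $d^{-t}$. For such a walk, let $y_j=\mathbf P^j(w_j,w_0)$, so that $y_0=1$. Call the walk *light* if $y_j\le\theta_0$ for some $j$. The light walks that end at a given vertex $w$ have total weight at most

$$\sum_{j=0}^t\sum_z\mathbf P^{t-j}(u,z)\,\theta_0\le(t+1)\theta_0 .$$

It remains to show that the other walks from $u$ have total weight at most $\eta$. Such a walk has $y_t>\theta_0\ge\lambda^t$, so $y_{j+1}>\lambda y_j$ for some $j<t$. Also, $y_j\in(\theta,2\theta]$ for some scale $\theta$. It follows that

$$w_0\in X(w_{j+1},\theta)\cap X(w_j,\theta).$$

Fix $j$, $\theta$ and the initial part $w_t,\dots,w_j$ of the walk. By (3), there are at most $\lambda/\theta$ choices for $w_0$. For each choice, the continuations from $w_j$ to $w_0$ have total weight at most $\mathbf P^j(w_j,w_0)\le2\theta$. The initial parts have total weight at most 1. Summing over $j$ and $\theta$ gives at most $2\lambda t(L+1)=\eta$. ∎

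## 4 Heavy Hitter Maintenance

We now prove Theorem 1.4. We first state the guarantee for a single flat piece and derive the theorem from it. The following subsections prove that guarantee. Set

$$\rho=\frac1{\Gamma m^2},\qquad\kappa=1+\frac{m\Gamma^2}{\rho},\qquad\nu=1+k\log\kappa,\qquad\ell=\nu kL^3 .$$

Both $\nu$ and $\ell$ are polylogarithmic.

A vector $\mu$ is in *stored form with $q$ terms* if $\mu=\sum_{i=1}^q\alpha_iw^{(i)}$, where $\alpha_i\ge0$ and $w^{(i)}\ge0$. Each $w^{(i)}$ is held in a balanced search tree that is sorted by value and keeps subtree sums. Each edge occurs in at most three of these trees.

After $O(q)$ preprocessing, reading an entry and sampling take $\tilde O(1)$ time. If $\mu_e\ge\theta$, then one of its three summands is at least $\theta/3$. So listing these edges takes $\tilde O(q+\|\mu\|_1/\theta)$ time.

**Lemma 4.1.** *Let $(H,d)$ be flat, and let $\mathbf B_H$ be a two-block matrix on $H$, with $k$ and $\Gamma$ as in Theorem 1.4. There is a data structure that supports edge deletions and $\operatorname{poly}(m)$ queries. It may itself expel edges from $H$, at most $n_Hd/L^3$ in total. On a query $h$, it returns $\mu$ in stored form with $n_H+1$ terms, such that*

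$$\mu_e\ge(\mathbf B_Hh)_e^2\ \text{ for all }e,\qquad\|\mu\|_1\le\widehat O\big(\|\mathbf B_Hh\|^2+\rho\|h\|^2\big).$$

*The total time is $\widehat O(n_Hd)$, plus $\widehat O(n_H)$ per query. The guarantees hold with high probability against an adaptive adversary.*

*Proof of Theorem 1.4.* We keep the edges in levels $0,1,2,\dots$, as in a binary counter. At the $i$-th insertion, let $2^j$ be the largest power of two dividing $i$. We discard the levels below $j$ and build level $j$ from their remaining edges and the new edge. This level has at most $2^j$ edges.

To build a level, we apply Theorem 3.2 and initialize Lemma 4.1 on each piece. A deletion is passed to the piece that holds the edge. Expelled edges are inserted again before the next operation, and these insertions also advance the counter.

**Updates.** During the first $I$ insertions, the levels that are built have total size at most $I(1+\log I)$. A level built from $m'$ edges expels at most $\sum_Hn_Hd_H/L^3\le m'/L^2$ edges over its lifetime. If $I_0$ of the $I$ insertions are external, then

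$$I\le I_0+I(1+\log I)/L^2 .$$

Since $I_0\le\operatorname{poly}(m)$, this inequality fails at $I=2I_0+1$. The counter advances in steps of one, so $I\le2I_0$ always holds. Thus there are $O(L)$ levels. All work on them, apart from the $\widehat O(n_H)$ per piece and query, takes $\widehat O(I_0)$ time.

**Queries.** Give every copy of a vertex $u$ the block $h_u$, query all pieces, and combine their vectors $\mu$. The pieces have $\widehat O(N)$ vertices in total, which bounds the time and the number of terms. They also have at most $O(L^2m)\le m^2$ vertices in total. Hence the additive terms $\rho\|h\|^2$ of Lemma 4.1 sum to at most $\|h\|^2/\Gamma$.

Each decomposition uses fresh randomness, and flatness survives all deletions. The guarantees therefore hold against an adaptive adversary. ∎

### 4.1 Local Normalization

From now on we fix a flat pair $(H,d)$. All matrices refer to its current edge set. Define

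$$\mathbf K=\mathbf B_H^\top\mathbf B_H+\rho\mathbf I,\qquad\mathbf G_u=\rho\mathbf I+\sum_{e\ni u}a_{e,u}a_{e,u}^\top .$$

Let $\mathbf G$ be the block diagonal matrix with blocks $\mathbf G_u$. It is the block diagonal part of $\mathbf K$. Both matrices only decrease over time, and $\rho\mathbf I\preceq\mathbf G\preceq\kappa\rho\mathbf I$.

We maintain each $\mathbf G_u$ explicitly, together with an earlier value $\mathbf D_u$ of it. Let $\mathbf D$ be the block diagonal matrix with blocks $\mathbf D_u$. To *refresh* $u$, we set $\mathbf D_u\leftarrow\mathbf G_u$ and then expel every edge $e\ni u$ with $a_{e,u}^\top\mathbf D_u^{-1}a_{e,u}>\ell/d$.

Every vertex is refreshed at the start. It is refreshed again whenever deletions or expulsions lead to $\det\mathbf G_u<\frac12\det\mathbf D_u$.

**Lemma 4.2.** *Between operations, every vertex $u$ and edge $e\ni u$ satisfy*

$$\mathbf G_u\preceq\mathbf D_u\preceq2\mathbf G_u,\qquad a_{e,u}^\top\mathbf D_u^{-1}a_{e,u}\le\ell/d.\tag{4}$$

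*Each vertex is refreshed at most $\nu$ times. At most $n_Hd/L^3$ edges are expelled, and the total time is $\tilde O(n_Hd)$.*

*Proof.* The eigenvalues of $\mathbf D_u^{-1}\mathbf G_u$ lie in $(0,1]$, and their product is at least $1/2$. So each of them is at least $1/2$. The second part of (4) is enforced by the last refresh of $u$.

Every refresh after the first reduces $\det\mathbf D_u$ by at least half, and this determinant stays in $[\rho^k,(\kappa\rho)^k]$. This gives the bound $\nu$.

At a refresh, the values $a_{e,u}^\top\mathbf D_u^{-1}a_{e,u}$ add up to at most $k$. So at most $kd/\ell$ edges are expelled, in $\tilde O(d)$ time. The total number expelled is at most $n_H\nu kd/\ell=n_Hd/L^3$. ∎

### 4.2 Norm Bounds

The next lemma is the only place where flatness is used. The projection in it appears only in the analysis. Let

$$\Lambda=4(4\ell)^{2t}(t+1)R=\widehat O(1).$$

**Lemma 4.3.** *At any time between operations, there is an orthogonal projection $\Pi$ of rank at most $k\Lambda$ such that every $h$ satisfies*

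$$\|(\mathbf I-\Pi)\mathbf G^{1/2}h\|\le\sqrt2\,\|h\|_{\mathbf K}.\tag{5}$$

*Moreover, for every $h$ and every set $U$ of at most $n_H/(4\Lambda)$ vertices,*

$$\|h\|_{\mathbf G}\le2\|h_{V(H)\setminus U}\|_{\mathbf G}+2\sqrt2\,\|h\|_{\mathbf K}.\tag{6}$$

*Proof.* Write $\mathbf G^{-1/2}\mathbf K\mathbf G^{-1/2}=\mathbf I+\mathbf M$. The diagonal blocks of $\mathbf M$ are zero. Its other blocks are

$$\mathbf M_{uv}=\sum_{e=uv}\mathbf G_u^{-1/2}a_{e,u}a_{e,v}^\top\mathbf G_v^{-1/2}.$$

By (4), we have $\|\mathbf G_u^{-1/2}a_{e,u}\|^2\le2\ell/d$. So $\|\mathbf M_{uv}\|\le2\ell\,\mathbf P(u,v)$ in operator norm, and therefore

$$\|(\mathbf M^t)_{uw}\|\le(2\ell)^t\,\mathbf P^t(u,w).$$

Let $\Pi$ project onto the eigenvectors of $\mathbf I+\mathbf M$ with eigenvalue at most $1/2$. Since $\mathbf I+\mathbf M$ is positive definite, (5) follows.

Let $\alpha$ be the maximum of $\|x_u\|$ over all vertices $u$ and all unit vectors $x$ in the range of $\Pi$. (If $\Pi=0$, let $\alpha=0$.) On this range, the eigenvalues of $\mathbf M$ are at most $-1/2$. So any such $x$ equals $\mathbf M^tx'$ for some $x'$ in the range with $\|x'\|\le2^t$.

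Let $\tau=(t+1)R/n_H$, and split each entry $\mathbf P^t(u,w)$ into $\min\{\mathbf P^t(u,w),\tau\}$ and the excess. For fixed $u$, the squares of the first parts add up to at most $\tau$. By flatness, the excesses add up to at most $\eta$. Using Cauchy–Schwarz for the first parts,

$$\|x_u\|\le(2\ell)^t\sum_w\mathbf P^t(u,w)\|x'_w\|\le(2\ell)^t\Big(\sqrt\tau\,\|x'\|+\eta\max_w\|x'_w\|\Big)\le(4\ell)^t(\sqrt\tau+\eta\alpha).$$

We have $(4\ell)^t=2^{O(L^{1/3}\log L)}$, so $(4\ell)^t\eta\le1/2$. Taking the maximum over $x$ and $u$ gives $\alpha\le2(4\ell)^t\sqrt\tau$, that is, $\alpha^2\le\Lambda/n_H$.

Each diagonal block of $\Pi$ has operator norm at most $\alpha^2$. Hence $\operatorname{rank}\Pi=\operatorname{tr}\Pi\le n_Hk\alpha^2\le k\Lambda$.

For (6), let $x=\mathbf G^{1/2}h$. By (5),

$$\|x_U\|\le\|(\Pi x)_U\|+\|(\mathbf I-\Pi)x\|\le\alpha\sqrt{|U|}\,\|x\|+\sqrt2\|h\|_{\mathbf K}\le\tfrac12\|x\|+\sqrt2\|h\|_{\mathbf K}.$$

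Substitute this into $\|x\|\le\|x_{V(H)\setminus U}\|+\|x_U\|$ and rearrange. ∎

### 4.3 Witnesses

The data structure stores a list of vectors, called *witnesses*, as the columns of a matrix $\mathbf Z$. The list is initially empty. For a vector $h$, define

$$\Psi(h)=\min_y\ \|h-\mathbf Zy\|_{\mathbf D}^2+\|y\|^2 .$$

This quantity controls the size of the terms in the best splitting (2). Let

$$J=\lceil2k\Lambda\log\kappa\rceil,\qquad\beta=257J^2,\qquad J^*=(1+4\Lambda\nu)J .$$

All three are $\widehat O(1)$.

**Lemma 4.4.** *Suppose that each witness $z$ satisfies $\|z\|_{\mathbf K}=1$ and $\Psi(z)>\beta$ immediately before it is added. Then at most $J^*$ witnesses are ever added.*

*Proof.* Divide the witnesses greedily into consecutive *phases*. A phase ends before the first witness that comes more than $n_H/(4\Lambda)$ refreshes after the first witness of the phase. There are at most $\nu n_H$ refreshes in total, so there are at most $1+4\Lambda\nu$ phases.

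Suppose some phase contains $J$ witnesses $z_1,\dots,z_J$, in order of arrival. A superscript $(j)$ refers to the moment just before $z_j$ is added. Since $\mathbf K$ decreases,

$$\|z_i\|_{\mathbf K^{(j)}}\le1\quad\text{for all }i\le j.\tag{7}$$

**A small combination.** Let $x_i=(\mathbf G^{(J)})^{1/2}z_i$. We have $\|z_i\|^2\le1/\rho$, so $\|x_i\|^2\le\kappa$. The $2^J$ subset sums of the vectors $\Pi^{(J)}x_i$ lie in a ball of radius $J\sqrt\kappa$, in a space of dimension at most $k\Lambda$.

If these sums had pairwise distances greater than 1, comparing volumes would give

$$2^J\le(1+2J\sqrt\kappa)^{k\Lambda}\le\kappa^{3k\Lambda/2}.$$

Here we used $3J\le m\le\kappa$. This contradicts the choice of $J$. So there is a nonzero $\sigma\in\{-1,0,1\}^J$ with $\|\Pi^{(J)}\sum_i\sigma_ix_i\|\le1$.

Let $j$ be the last index with $\sigma_j\ne0$. After a change of sign, we may assume $\sigma_j=1$. Put $z=\sum_i\sigma_iz_i$. By (5) and (7),

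$$\|z\|_{\mathbf G^{(J)}}\le1+\sqrt2J\le3J .$$

**Going back to time $j$.** Let $U$ be the set of vertices refreshed between the arrivals of $z_j$ and $z_J$. Then $|U|\le n_H/(4\Lambda)$. For $u\notin U$, (4) gives

$$\mathbf G_u^{(j)}\preceq\mathbf D_u^{(j)}=\mathbf D_u^{(J)}\preceq2\mathbf G_u^{(J)}.$$

Applying (6) at time $j$, and using (7), we obtain

$$\|z\|_{\mathbf G^{(j)}}\le2\cdot3\sqrt2J+2\sqrt2J=8\sqrt2J .$$

Hence $\|z\|_{\mathbf D^{(j)}}^2\le256J^2$. But $z=z_j-\mathbf Z^{(j)}y$ for a vector $y$ with $\|y\|^2\le J$. Therefore $\Psi^{(j)}(z_j)\le257J^2=\beta$, which is a contradiction.

So every phase has fewer than $J$ witnesses. ∎

### 4.4 Answering Queries

*Proof of Lemma 4.1.* We handle deletions as in Lemma 4.2. We keep one search tree for the edges at each vertex, with all values equal to 1. We keep one more tree with the values

$$w_e=\sum_j(\mathbf B_Hz_j)_e^2,$$

where the sum is over all witnesses. Since $\|z_j\|_{\mathbf K}\le1$, we have $\|w\|_1\le J^*$. Adding a witness takes one pass over the edges, which costs $\tilde O(n_Hd)$ time.

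A query $h=0$ is answered by $\mu=0$. Any other query is answered in three steps.

1. Compute the minimizer $y$ in $\Psi(h)$ by solving $(\mathbf Z^\top\mathbf D\mathbf Z+\mathbf I)y=\mathbf Z^\top\mathbf Dh$. Let $h'=h-\mathbf Zy$. For $e=uv$, define

$$\mu_e=\frac{3\ell}{d}\big(\|h'_u\|_{\mathbf D_u}^2+\|h'_v\|_{\mathbf D_v}^2\big)+3\|y\|^2w_e .$$

2. Compute an estimate $\xi$ of $\|h\|_{\mathbf K}^2$ with additive error at most $\Psi(h)/(4\beta)$.
3. If $\xi<\Psi(h)/(2\beta)$, compute $\|h\|_{\mathbf K}$ exactly, add the witness $h/\|h\|_{\mathbf K}$, and repeat Step 1. In either case, return $\mu$.

**Step 1.** This step takes $\widehat O(n_H)$ time and yields a stored form with $n_H+1$ terms. By (4) and Cauchy–Schwarz,

$$\langle a_{e,u},h'_u\rangle^2\le\frac\ell d\|h'_u\|_{\mathbf D_u}^2,\qquad(\mathbf B_H\mathbf Zy)_e^2\le\|y\|^2w_e .$$

Together with (2), this gives $\mu_e\ge(\mathbf B_Hh)_e^2$. Since degrees are at most $d$, we also have

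$$\|\mu\|_1\le3\ell\|h'\|_{\mathbf D}^2+3J^*\|y\|^2\le C_0\Psi(h),\qquad\text{where }C_0=3(\ell+J^*).$$

**Step 2.** If $\mu=0$, then $\mathbf B_Hh=0$ and we know $\|h\|_{\mathbf K}$ exactly. Otherwise, draw $e$ with probability $\mu_e/\|\mu\|_1$ and evaluate $\|\mu\|_1(\mathbf B_Hh)_e^2/\mu_e$. This random variable lies in $[0,C_0\Psi(h)]$ and has mean $\|\mathbf B_Hh\|^2$.

Average $O(C_0^2\beta^2L)=\widehat O(1)$ fresh samples and add $\rho\|h\|^2$. By Hoeffding's inequality, the result has the required accuracy with high probability.

**Step 3.** If $\xi\ge\Psi(h)/(2\beta)$, then $\Psi(h)\le4\beta\|h\|_{\mathbf K}^2$.

Otherwise, $\|h\|_{\mathbf K}^2<3\Psi(h)/(4\beta)$, so the new witness satisfies the hypothesis of Lemma 4.4. Once it is added, we can represent $h$ by this witness alone, which gives $\Psi(h)\le\|h\|_{\mathbf K}^2$.

In both cases, $\|\mu\|_1\le4\beta C_0\|h\|_{\mathbf K}^2=\widehat O(\|h\|_{\mathbf K}^2)$. By Lemma 4.4, the passes over the edges take $\widehat O(n_Hd)$ time in total. ∎

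## 5 Linear Programming Algorithm

We now combine Theorem 1.4 with the IPM of [BLL+21], which we use without modification. We first make the constraint matrix full rank and state what the IPM requires. We then implement its data structures.

### 5.1 Invertibility and the IPM

For each equality constraint, add a slack variable with cost 0 and range $[-\delta/2,\delta/2]$. This does not increase the optimum. A solution of the new LP with error $\delta/2$ restricts to a solution of (1) with error $\delta$.

We may therefore assume that $\mathbf A$ contains the $n\times n$ identity matrix among its rows. Variables whose rows are zero can be optimized separately. To obtain its initial point, the IPM appends at most $n$ further rows with one nonzero entry each. We keep the names $\mathbf A$ and $m$ for the extended matrix and its number of rows.

The IPM uses the following three data structures. Each must work against an adaptive adversary. Each must support initialization in $O(\chi m)$ time, and a change to one entry of its stored vectors in $O(\chi)$ amortized time.

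- **HeavyHitter** stores $g\in\mathbb R^m_{\ge0}$. Given $h$ and $\epsilon$, it returns all $i$ with $|(\mathbf G\mathbf Ah)_i|\ge\epsilon$, in time $O(\chi\epsilon^{-2}\|\mathbf G\mathbf Ah\|^2+Q)$.

- **HeavySampler** stores $g,\bar\tau\in\mathbb R^m_{>0}$ with $\|\bar\tau\|_1=O(n)$. Given $h\neq0$, it returns a diagonal matrix with independent entries, in expected time $O(Q)$. The $i$-th entry is $1/p_i$ with probability $p_i$ and is 0 otherwise. For a prescribed $C_1=\tilde O(1)$, the probabilities must satisfy

$$p_i\ge\min\Big\{1,\ C_1\Big(\frac m{\sqrt n}\cdot\frac{(\mathbf G\mathbf Ah)_i^2}{\|\mathbf G\mathbf Ah\|^2}+\frac1{\sqrt n}+\bar\tau_i\Big)\Big\}.\tag{8}$$

- **InverseMaintenance** stores $v,\bar\sigma\in\mathbb R^m_{>0}$. Here $\|\bar\sigma\|_1=O(n)$, and $2\bar\sigma$ bounds the leverage scores of $\mathbf V^{1/2}\mathbf A$ from above. It is given $z$, $\epsilon$ and $\bar v$ with $\mathbf A^\top\bar{\mathbf V}\mathbf A\approx_{1/2}\mathbf A^\top\mathbf V\mathbf A$. It returns $\mathbf H^{-1}z$ for some $\mathbf H\approx_\epsilon\mathbf A^\top\bar{\mathbf V}\mathbf A$, in time $O(Q+\operatorname{nnz}(\bar{\mathbf V}\mathbf A)\log\epsilon^{-1})$. Between updates, calls with the same $\bar v$ and $\epsilon$ must use the same $\mathbf H$.

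**Lemma 5.1** ([BLL+21]). *Suppose $\mathbf A$ has at most $s\le\chi$ nonzeros per row, the three data structures exist, and $W/\delta$ is quasi-polynomially bounded. Then a feasible LP (1) can be solved with the guarantees of Theorem 1.1, with high probability, in time*

$$\tilde O\big(\chi m+\sqrt n\,(Q+sn)\big).$$

This is the path-following bound of [BLL+21, Theorem 6.1 and Lemma 6.7], with their parameters set to $P=\chi m$ and $c_i=\chi$. It is combined with the initial and final points from the proof of their Theorem 1.1. Condition (8) is their sufficient condition for a valid sampling distribution. The same reduction is used in [JKLS25].

We also need that the numbers passed to the data structures are not too large. By the bound in [BLL+21] on parameter changes along the central path, all nonzero scalings and their inverses are quasi-polynomially bounded. The same holds for the inverse accuracies $1/\epsilon$.

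Each query vector is a sum of polynomially many solutions of linear systems. Their matrices approximate $\mathbf A^\top\mathbf V\mathbf A$ for such scalings $\mathbf V$, and their right-hand sides are quasi-polynomially bounded. Since $\mathbf A$ contains the identity, the solutions are quasi-polynomially bounded as well. Let $\Gamma_0$ be a common quasi-polynomial bound on all these quantities and on the entries of $\mathbf A$.

### 5.2 Implementing the IPM

*Proof of Theorem 1.1.* We prove the general statement. The $s$-sparse case follows by taking the two halves of each support, which gives $N=O(n^{\lceil s/2\rceil})$ sets.

Add the $n$ singleton sets to the given family, to cover the appended rows, and discard the unused sets. Let $k$ be the largest size of a set. Create a left and a right vertex for every set. This gives $N'=O(N+n)$ vertices.

Row $i$ of $\mathbf G\mathbf A$ becomes an edge between the left vertex of its first set and the right vertex of its second set. The entries in the first set form the vector at the left endpoint. The remaining entries form the vector at the right endpoint.

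For $h\in\mathbb R^n$, let $\tilde h_u$ be the restriction of $h$ to the set $u$, padded with zeros to length $k$. The resulting two-block matrix satisfies

$$\mathbf B\tilde h=\mathbf G\mathbf Ah,\qquad\|\tilde h\|^2\le N'\|h\|^2 .$$

We maintain $\mathbf B$ by Theorem 1.4 with $\Gamma=kN'\Gamma_0^4$. A change to $g_i$ is one deletion and one insertion.

**HeavyHitter.** Query $\tilde h$, list the edges with $\mu_e\ge\epsilon^2$, and evaluate these rows exactly. Since $\epsilon^{-2}\|\tilde h\|^2/\Gamma\le1$, this takes $\widehat O(N'+\epsilon^{-2}\|\mathbf G\mathbf Ah\|^2)$ time.

**HeavySampler.** We also maintain the nonzero entries of $\mathbf A^\top\mathbf G^2\mathbf A$, at $\tilde O(1)$ cost per update. This lets us compute $\|\mathbf G\mathbf Ah\|^2$ in $O(n^2)$ time.

Here $g$ is positive, so the identity rows give $\|\mathbf G\mathbf Ah\|^2\ge\|h\|^2/\Gamma_0^2\ge\|\tilde h\|^2/\Gamma$. A query to Theorem 1.4 therefore yields $\|\mu\|_1\le\widehat O(\|\mathbf G\mathbf Ah\|^2)$. Define

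$$q_i=C_1\Big(\frac m{\sqrt n}\cdot\frac{\mu_i}{\|\mathbf G\mathbf Ah\|^2}+\frac1{\sqrt n}+\bar\tau_i\Big).$$

Then $\|q\|_1=\widehat O(m/\sqrt n+n)$. If we keep $\bar\tau$ in a search tree, each of the three summands supports reading, sampling and listing. Hence so does $q$.

List all $i$ with $q_i\ge1/2$, and select them with probability $p_i=1$. Then draw indices independently from $q/\|q\|_1$, where the number of draws is Poisson distributed with mean $2\|q\|_1$. Each remaining index is hit independently, with probability $p_i=1-e^{-2q_i}\ge q_i$.

This gives (8), and each $p_i$ can be computed in $\tilde O(1)$ time. The expected time is $\widehat O(N'+n^2+m/\sqrt n)$.

**InverseMaintenance.** Keep $\bar\sigma$ in a search tree. At the first call after initialization or an update, sample $O(n\log m)$ rows in proportion to $\bar\sigma$. By leverage score sampling [CLM+15], the reweighted rows give a matrix $\mathbf S\approx_{1/2}\mathbf A^\top\mathbf V\mathbf A$ with high probability.

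The matrix $\mathbf S$ has $\tilde O(n)$ nonzeros. So $n$ steps of conjugate gradients apply $\mathbf S^{-1}$ exactly, in $\tilde O(n^2)$ time.

We have $\mathbf S\approx_1\mathbf A^\top\bar{\mathbf V}\mathbf A$. Starting from $x=0$, perform $O(\log\epsilon^{-1})$ iterations of

$$x\leftarrow x+e^{-1}\mathbf S^{-1}\big(z-\mathbf A^\top\bar{\mathbf V}\mathbf Ax\big).$$

The result is $\mathbf H^{-1}z$ for a symmetric $\mathbf H\approx_\epsilon\mathbf A^\top\bar{\mathbf V}\mathbf A$ that depends only on $\mathbf S$, $\bar v$ and $\epsilon$.

**Overall complexity.** All three data structures exist with $\chi=\widehat O(1)$ and $Q=\widehat O(N+n^2+m/\sqrt n)$. Lemma 5.1 gives total time $\widehat O(m+N\sqrt n+n^{2.5})$. ∎

*Proof of Theorem 1.2.* Scale the costs, and $\epsilon$ with them, so that $\|C\|_\infty\le1$. We may assume $\epsilon<1$. The problem is a feasible $s$-sparse LP with $n^s$ variables in $[0,1]$ and $sn$ equality constraints.

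Apply Theorem 1.1 with $\delta=\epsilon/((2s+2)n)$. Since $\lceil s/2\rceil+1/2\le s$, this takes $n^{s+o(1)}$ time. We obtain a tensor $X\ge0$ of cost at most $\mathrm{OPT}+\delta$, whose marginals are correct up to $\delta$ in each entry.

We round $X$ as in [AWR17, LHCJ22]. For $j=1,\dots,s$ in turn, scale down every slice in direction $j$ whose mass exceeds its target, so that it meets the target. This removes mass at most $sn\delta$.

The remaining deficits $\Delta_1,\dots,\Delta_s\in\mathbb R^n_{\ge0}$ all have the same total mass $\gamma\le(s+1)n\delta$. If $\gamma>0$, add the tensor $\gamma^{1-s}\Delta_1\otimes\dots\otimes\Delta_s$. The marginals are now exact.

The rounding takes $O(n^s)$ time and changes $X$ by at most $(2s+1)n\delta$ in $\ell_1$-norm. The final cost is therefore at most $\mathrm{OPT}+\epsilon$. ∎
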